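\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\QED}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pf}[1]{\noindent{\bf Proof#1:}\ }
\newcommand{\rd}{{\rm d}}
\newcommand{\rG}{{\rm G}}
\newcommand{\rT}{{\rm T}}
\newcommand{\cg}{\mathfrak{g}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\CS}{{\rm CS}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\ind}{{\rm ind}\,}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
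\newtheorem{prp}[dfn]{Proposition}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{ex}[dfn]{Example}

\begin{document}

\title{Donaldson invariants count holomorphic triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a four-dimensional version of the Atiyah-Floer conjecture. A trisection of a closed $4$-manifold $X$ determines three Lagrangians in the singular moduli space of flat ${\rm SU}(2)$-connections over the central surface. For simply connected $X$ with $b^+>1$, and after at most three stabilizations of the trisection, we show that the Donaldson polynomials of $X$ are signed counts of holomorphic triangles with boundary on these Lagrangians. The proof has two steps. The Donaldson polynomials are first expressed by anti-self-dual instantons with Lagrangian boundary conditions on the product of a triangle and the surface. These instantons are then identified with holomorphic triangles by solving a Dirichlet problem. No adiabatic limit is needed.
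\end{abstract}

\section{Introduction}

Let $\Si$ be a closed Riemann surface and let $M_\Si$ be the moduli space of flat ${\rm SU}(2)$-connections over it. A connection on a product $\Delta\times\Si$ of two surfaces gives a family of connections over $\Si$. When $\Si$ is shrunk, the anti-self-duality equation formally becomes the Cauchy-Riemann equation for maps $\Delta\to M_\Si$, and a handlebody bounding $\Si$ becomes a Lagrangian boundary condition. In dimension three this picture leads to the Atiyah-Floer conjecture \cite{A}. In dimension four it predicts that Donaldson's polynomial invariants \cite{D1} can be computed from holomorphic curves in $M_\Si$. This prediction is part of the field theory in dimensions $2$, $3$ and $4$ proposed by Donaldson and Fukaya, see \cite{DF,W4}.

The trisections of Gay and Kirby \cite{GK} give the prediction a simple form. Every closed oriented $4$-manifold is built from $\Delta\times\Si$, with $\Delta$ a triangle, by attaching a thickened handlebody along each edge and a $1$-handlebody at each corner. So its invariants should count holomorphic triangles. Gukov \cite{G} formulated this on physical grounds, using the dimensional reduction of \cite{BJSV}. The purpose of this paper is to prove it.

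The closest earlier comparisons concern bundles that are nontrivial over $\Si$, for which the moduli space is smooth. Dostoglou and Salamon \cite{DS} treated mapping tori, and Mu\~noz \cite{Mu} identified the Floer ring of $S^1\times\Si$ with quantum cohomology. Daemi, Fukaya and Lipyanskiy \cite{DFL} proved the Atiyah-Floer conjecture for admissible bundles. Wuebben \cite{Wu} has recently shown that isomorphisms of their type take the cobordism maps of framed instanton homology to triangle maps. (He works modulo two and refers to sequels for integer coefficients; closed pairings are not treated in \cite{Wu}.) In a trisection the bundle over $\Si$ is necessarily trivial, so $M_\Si$ is singular, and all three Lagrangians pass through the singular set.

Our starting point is the boundary value problem introduced by Salamon \cite{Sa} and analyzed by Wehrheim \cite{W1,W2,W3}, in which the restriction of an instanton to each slice $\Si$ of the boundary lies in a gauge invariant Lagrangian submanifold. The theory was developed further in \cite{MW,SW}. Salamon's program compares this problem with the closed manifold on one side and with holomorphic curves on the other, each time by degenerating a metric. We make both comparisons, but by different methods.

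\section*{The main results}

Throughout, $\rG={\rm SU}(2)$, its Lie algebra $\cg$ has the inner product $-{\rm tr}(\xi\eta)$, and the space $\cA(\Si)$ of connections has the symplectic form $\omega(\alpha,\beta)=\int_\Si\la\alpha\wedge\beta\ra$.

Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b^+>1$. Let $Q\to X$ be a complex line bundle whose first Chern class $w$ is nonzero modulo $2$. Fix $m\geq0$ and $\kappa\in\Z-\frac14w^2$ with
$$
2m=8\kappa-3(1+b^+).
$$
The Donaldson polynomial $D^w_X(S_1,\ldots,S_m)$, for $S_j\in H_2(X;\Z)$, is the intersection number of the classes $\mu(S_j)=-\frac14p_1/S_j$ on the moduli space of ${\rm SO}(3)$-instantons with $w_2\equiv w$ and charge $-\frac14p_1=\kappa$, see \cite[Chapter~9]{DK}.

Choose a trisection of $X$. It has a central surface $\Si$ of genus $g$, three handlebodies $H_0,H_1,H_2$ bounding $\Si$, and three sectors $\natural^{k_i}S^1\times B^3$. We assume $k_i\geq3$, which holds after three stabilizations. Then $g=b_2(X)+k_0+k_1+k_2\geq11$. Let $\Delta$ be a disc with three boundary punctures and edges $\pd_i\Delta\cong\R$, and let $\bar\Delta$ be the closed disc. We give $\Delta$ a metric that is a product near the edges and has strip-like ends $[0,\infty)\times[0,1]$. We fix any metric on $\Si$, and choose orientations such that the K\"ahler surface $\Delta\times\Si\subset X$ is positively oriented.

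Choose square roots of $Q$ over $\Si$ and over each $H_i$. Over $\Si$ they differ by characters $\epsilon_i:\pi_1\Si\to\{\pm1\}$. Put
$$
N_i:=\epsilon_i\cdot\Hom(\pi_1H_i,\rG)\;\subset\;\cR:=\Hom(\pi_1\Si,\rG).
$$
Each $N_i$ is a copy of $\rG^g$, and the pairwise intersections are clean and are copies of the $\rG^{k_i}$. A common point of all three would be central, as $\pi_1X=1$, and would give a square root of $Q$ over $X$. Hence
\begin{equation}\label{empty}
N_0\cap N_1\cap N_2=\emptyset .
\end{equation}
By \cite{NS}, $M_\Si=\cR/\rG$ is the projective variety of semistable rank two bundles with trivial determinant. The irreducible representations form the complex manifold $M^s$ of stable bundles.

We perturb one boundary condition as follows. A neighbourhood of $\cR$ in $\rG^{2g}$ has an invariant symplectic form, with a moment map whose zero set is $\cR$, and this form pulls back to $\omega$ on families of flat connections \cite{H,J}. The $N_i$ are Lagrangian \cite{MaW}. Fix an equivariant Weinstein neighbourhood of $N_0$ and a compact interval $I\subset\pd_0\Delta$. A {\bf perturbation} is a small, smooth, $\rG$-invariant function $f$ on $\R\times N_0$ with support in $I\times N_0$. By invariance, the graph $N_{0,s}$ of $\rd f_s$ lies in $\cR$. Put $N_{i,s}=N_i$ for $i=1,2$. The irreducible points of $N_{i,s}$ define a Lagrangian submanifold $L_{i,s}\subset M^s$, which we write as $L_i$ where it is unperturbed.

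\begin{dfn}
A {\bf triangle} is a smooth map $u:\Delta\to M^s$ with $u(s)\in L_{i,s}$ for $s\in\pd_i\Delta$ that converges on each end, exponentially with all derivatives, to a point of $L_i\cap L_j$. The limits are not prescribed. Its {\bf index} is that of the linearized Cauchy-Riemann operator $D_u$ with free limits.
\end{dfn}

Holomorphic will always refer to the integrable complex structure of $M^s$.

A {\bf tripod} $\Gamma\subset\Delta$ is an embedded tree whose three legs end on the three edges, away from $I$. The complex $X_\Gamma=(\Gamma\times\Si)\cup H_0\cup H_1\cup H_2$ is a spine of the trisection, so $H_2(X_\Gamma)\to H_2(X)$ is onto. Let $\cT_\Gamma$ be the Hilbert manifold of $W^{1,2}$-maps $\Gamma\to M^s$ that take the three feet to $L_0,L_1,L_2$. The universal ${\rm SO}(3)$-bundle over $M^s\times\Si$ extends over $L_i\times H_i$, and hence induces a bundle over $\cT_\Gamma\times X_\Gamma$. A lift of $S\in H_2(X)$ to $X_\Gamma$ thus gives a line bundle over $\cT_\Gamma$ with $c_1=-p_1/S$.

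Given $S_1,\ldots,S_m$, choose tripods $\Gamma_j$ with no point on three of them, and smooth sections $\sigma_j$ of the corresponding line bundles. The word generic for perturbations refers to an arbitrarily small ball $\cP$ in a Banach space, which is specified in section~\ref{trans}.\\

\noindent
{\bf Theorem A \; (Triangle formula)}\\ {\it
The following holds for generic $f\in\cP$.
\begin{enumerate}
\item[(i)] The space of triangles of index $2m$ is connected, and the line bundle $\det D_u$ over it is trivial. For every holomorphic triangle of index $2m$ the operator $D_u$ is surjective.
\item[(ii)] There is an orientation of $\det D_u$ such that, for all $S_1,\ldots,S_m$ and generic $\sigma_j$, the set
$$
\bigl\{u \text{ holomorphic triangle of index }2m \;\big|\; \sigma_j(u|_{\Gamma_j})=0\text{ for all }j\bigr\}
$$
is finite and its signed count is $4^m\,D^w_X(S_1,\ldots,S_m)$.
\end{enumerate}}

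In particular the triangle counts are diffeomorphism invariants of $X$, and they distinguish exotic smooth structures. The assumption on $w$ loses no information. By the blowup formula \cite{FS}, the polynomials of $X\#\overline{\mathbb{CP}}^2$ for the class $w+e$, with $e$ the exceptional class, determine all Donaldson invariants of $X$, including those with $w=0$ and those involving the point class.

To explain the proof, let $\cL_{i,s}\subset\cA(\Si)$ be the set of flat connections with holonomy in $N_{i,s}$. It is a gauge invariant Lagrangian submanifold \cite[Section~2]{SW}. Consider the boundary value problem on $\Delta\times\Si$,
\begin{equation}\label{bvp}
F_\A+*F_\A=0,\qquad \A|_{\{s\}\times\Si}\in\cL_{i,s}\quad\text{for } s\in\pd_i\Delta .
\end{equation}
Its finite energy solutions will be called instantons. They have a charge, and they converge to flat connections on the three ends.\\

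\noindent
{\bf Theorem B \; (Removal of the handlebodies)}\\ {\it
The count of instantons of charge $\kappa$ on $\Delta\times\Si$, with constraints for $S_1,\ldots,S_m$ supported near the $\Gamma_j\times\Si$ as in section~\ref{gluing}, is well defined and equals $4^mD^w_X(S_1,\ldots,S_m)$.}\\

We call a connection $\A$ {\bf stable} if its limits are irreducible and every slice $\A|_{\{z\}\times\Si}$ defines a stable bundle. The isomorphism classes of these bundles form a triangle $u_\A$.\\

\noindent
{\bf Theorem C \; (Correspondence)}\\ {\it
For every product metric as above and every perturbation $f$ the following holds.
\begin{enumerate}
\item[(i)] The map $\A\mapsto u_\A$ is a bijection from gauge equivalence classes of stable instantons to holomorphic triangles.
\item[(ii)] It identifies the kernels and the cokernels of the linearized operators.
\item[(iii)] These identifications extend to an isomorphism of determinant line bundles over the space of all stable connections modulo gauge, and this space is weakly homotopy equivalent to the space of triangles.
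\end{enumerate}}

Theorem B is proven in section~\ref{gluing}, after analytic preparations in section~\ref{comp}. We pass from $\Delta\times\Si$ to $X$ by attaching and detaching pieces that carry only flat connections in the relevant range of energies. Some of these pieces have an end on which a handlebody meets its own Lagrangian boundary condition. This device is adapted from \cite{LL,F,DFL}. For Floer homology, related results are the open-closed isomorphism of Salamon and Wehrheim (see the account in \cite{Wu}) and the collapse theorem of \cite{Wu}.

Theorem C is proven in section~\ref{corr}. It rests on Donaldson's solution of the Dirichlet problem for the Hermitian Yang-Mills equation \cite{D2}: a complex gauge transformation that is the identity on the boundary does not disturb the nonlocal condition in (\ref{bvp}). For vortices with finite dimensional target a correspondence of this kind is due to Venugopalan \cite{V}.

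Theorem C needs an integrable complex structure, so transversality has to come from the boundary condition. This is why we let the Lagrangian move. The remaining difficulty is the singular set of $M_\Si$, and in particular the triangles that lie entirely inside it. These are excluded in section~\ref{trans}, using $b^+>0$.

\section*{Outlook}

We obtain the finiteness and invariance of the triangle count from gauge theory. It would be interesting to prove them directly in $M_\Si$. The assumption $k_i\geq3$ keeps the triangles that are counted away from the singular set. For trisections of small genus one should expect correction terms, which we do not determine. We also do not treat manifolds with nontrivial fundamental group, groups of higher rank, or the Floer homology of $3$-manifolds.

\section{Compactness and Fredholm theory}\label{comp}

We work on a class of manifolds that contains both $X$ and $\Delta\times\Si$.

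\begin{dfn}
A {\bf handle system} in $X$ consists of finitely many disjoint $1$-handlebodies $V_e\cong\natural^{k_e}S^1\times B^3$ with $k_e\geq3$, and finitely many disjoint {\bf bridges} $[0,1]\times H_b$. Here $H_b$ is a $3$-dimensional handlebody, and the bridge meets $\bigcup V_e$ exactly in $\{0,1\}\times H_b\subset\bigcup\pd V_e$. The {\bf exterior} $W$ is the complement in $X$ of all $V_e$ and all $[0,1]\times{\rm int}\,H_b$.
\end{dfn}

Thus $W$ has boundary components $\R\times\pd H_b$ and tubular ends $[0,\infty)\times Y_e$, where $Y_e$ is $\pd V_e$ with the feet of the bridges removed. We write $n$ for the number of ends. The empty system has exterior $X$. The sectors and thickened handlebodies of the trisection form a system with exterior $W_\Delta=\Delta\times\Si$.

We use metrics of the form $\rd s^2+g_{Y_e}$ on the ends and $\rd s^2+\rd t^2+g_\Si$ near the boundary. The metrics $g_{Y_e}$ and $g_\Si$ are kept fixed. The boundary coordinate $s$ may be reparametrized on a compact set, which has no effect on local arguments. Any two such metrics are joined by a path.

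A connection on $W$ is a connection on the adjoint bundle of a rank two Hermitian bundle with determinant $Q$, and gauge transformations have determinant one. On each bridge, each $V_e$, and on $\Delta\times\Si$, a square root of $Q$ turns these into $\rG$-connections. The boundary condition is that each slice $\{s\}\times\pd H_b$ extends to a flat connection on $H_b$. On $W_\Delta$ we also allow a perturbation $f$, as in (\ref{bvp}). We write $\cL_s$ for the boundary condition in all cases. An {\bf instanton} is an anti-self-dual connection that satisfies it and has finite energy $E=\frac12\int|F|^2$.

We need the following results of \cite[Theorems A, B, C]{W1}, which hold for a fixed Lagrangian and $p>2$.
\begin{enumerate}
\item[(a)] Every $W^{1,p}_{\rm loc}$-solution is gauge equivalent to a smooth one.
\item[(b)] A sequence of solutions, for convergent metrics, with curvature bounded in $L^p_{\rm loc}$ has a subsequence that converges in $\cC^\infty_{\rm loc}$ up to gauge.
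\item[(c)] The operator $\rd_\A^*\oplus\rd_\A^+$, on forms $a$ with $*a|_{\pd W}=0$ and $a|_{\{s\}\times\Si}\in\rT\cL_s$, satisfies the local elliptic $W^{1,p}$-estimate. Weak solutions of the adjoint problem are of class $W^{1,p}_{\rm loc}$.
\end{enumerate}

For $x$ in a chart of $N_0$, choose a smooth family $a(s,x)$ of smooth flat connections with holonomy $\rd f_s(x)$ at a base point $z_0$. This can be done smoothly in $f$. Indeed, near a point of $\cR$ one assigns smoothly to each element of $\rG^{2g}$ a connection that is flat outside a disc, and is flat everywhere if the element lies in $\cR$. At $A=a(s,x)$ every $1$-form splits uniquely as $\alpha=\rd_A\xi+\pd_xa\cdot v+\alpha^\perp$ with $\xi(z_0)=0$ and $\alpha^\perp\in*\rT_A\cL_s$. Then
\begin{equation}\label{chart}
\Theta_s(\alpha)=\exp(\xi)^*a(s,x+v)+\alpha^\perp
\end{equation}
is a chart of the space of $L^p$-connections that takes $\rT_A\cL_s$ to $\cL_s$, as in \cite[Lemma~4.3]{W2}. Since the Liouville form restricts to $\rd f_s$ on the graph, we also have
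\begin{equation}\label{exact}
a^*\omega=\rd(h\,\rd s)
\end{equation}
for an invariant function $h=\pm\pd_sf$. On unperturbed boundary components the same notation applies with $h=0$.

\begin{lem}
Statements {\rm(a)--(c)} hold for the moving boundary condition $\cL_s$. In {\rm(b)} one may allow a $\cC^\infty$-convergent sequence of perturbations.
\end{lem}

\pf{}
The Lagrangian enters the proofs in \cite{W1} in two ways. The weak equations for the $\rd s$- and $\rd t$-components use only that the boundary slices are flat. The $\Si$-component is treated as a solution of a Cauchy-Riemann equation in a Banach space. There one passes to coordinates in which the Lagrangian is a fixed linear subspace; see steps I and II in the proof of \cite[Theorem~2.6]{W1}, and \cite[Section~3]{W1} for the linear case. These coordinates are already allowed to depend on $(s,t)$, and their derivatives in $s$ and $t$ only contribute to the inhomogeneous term. Formula (\ref{chart}) provides coordinates of the same form for $\cL_s$, and they converge with all derivatives when the perturbations do. With these coordinates the proofs are unchanged.
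\QED

The next two lemmas extend the bubbling analysis of \cite{W3,MW} to moving boundary conditions. Let $D_r$ be a half disc of radius $r\leq1$ centered at the boundary point $(s,t)=(0,0)$. Constants are uniform for perturbations in a $\cC^\infty$-bounded set.

\begin{lem}\label{small}
There are $\hbar,C>0$ such that every solution on $D_r\times\Si$ with energy at most $\hbar$ satisfies $\|F\|_{L^4(D_{r/2}\times\Si)}\leq C/r$. The same holds for discs in the interior of the collar.
\end{lem}

\pf{}
Let $\chi(s,t)$ be a cutoff function with $|\rd\chi|\leq C/r$, and put $\phi(s,t)=\|F\|_{L^2(\Si)}$ and $P=\int\chi^2|\nabla F|^2$. The Weitzenb\"ock formula gives
\begin{equation}\label{bochner}
P\leq C\int\chi^2|F|^3+Cr^{-2}+C\Bigl|\int_{t=0}\chi^2\la\nabla_tF,F\ra\Bigr| .
\end{equation}
The Sobolev inequality gives $\|\chi F\|^2_{L^4}\leq C(P+r^{-2})$. So the first integral is at most $C\hbar^{1/2}(P+r^{-2})$.

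Let $B_s,B_t$ be the mixed components of $F$, so that $B_t=*B_s$. The remaining components vanish on the boundary, and there the Bianchi identity gives $\nabla_tB_s=\nabla_sB_t=*\nabla_sB_s$. In a gauge without $\rd s$-component, with boundary slices $A(s)$, this shows that $\int_\Si\la\nabla_tF,F\ra=\pm2\omega(\dot A,\ddot A)$.

We estimate this at a given time $s_0$. Up to a fixed gauge transformation, $A(s)=\exp(\xi(s))^*a(s,x(s))$ with $\xi(s_0)=0$. With $\eta=\dot\xi(s_0)$ we have, at $s_0$,
$$
\dot A=\dot a+\rd_a\eta,\qquad
\ddot A=\ddot a+2[\dot a,\eta]+[\rd_a\eta,\eta]+\rd_a\ddot\xi .
$$
The map $(\dot x,\eta)\mapsto\pd_xa\cdot\dot x+\rd_a\eta$ from $\rT_xN_0\oplus W^{1,2}$ to $L^2$ has closed image. Its kernel has constant dimension $3$ and consists of the changes produced by conjugating $x(s)$ with a path in $\rG$. We can therefore arrange
$$
|\dot x|+\|\eta\|_{W^{1,2}}\leq C(1+\phi).
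$$
Since $\rd_a\dot A=0$, the term $\rd_a\ddot\xi$ does not contribute to $\omega(\dot A,\ddot A)$. By (\ref{exact}) the term $\pd_xa\cdot\ddot x$ in $\ddot a$ contributes $-\rd h_s(\ddot x)$. The term $\omega(\rd_a\eta,[\rd_a\eta,\eta])$ is bounded by $C\|\eta\|^3_{W^{1,2}}$, by the div-curl inequality \cite[Lemma~2.1]{MW}. Every other term contains a factor that is a derivative of $a(s,x)$, and these are bounded in $L^\infty$. Hence
$$
\omega(\dot A,\ddot A)=-\dot\lambda+O(1+\phi^3),\qquad \lambda:=\rd h_s(\dot x)=O(1+\phi).
$$
As $h$ is invariant, $\lambda$ does not depend on the conjugation of $x(s)$. We integrate $\dot\lambda$ by parts and use Young's inequality. This bounds the last term of (\ref{bochner}) by $C\int_{t=0}\chi^2\phi^3+Cr^{-2}$.

Finally $|\rd\phi|\leq\|\nabla F\|_{L^2(\Si)}$. The embedding $W^{1,1}\subset L^2$ in the half plane gives $\|\chi\phi^2\|_{L^2}\leq C\hbar^{1/2}(P+r^{-2})^{1/2}$, and so
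$$
\int_{t=0}\chi^2\phi^3\leq\int|\pd_t(\chi^2\phi^3)|
\leq C\|\chi\phi^2\|_{L^2}(P+r^{-2})^{1/2}\leq C\hbar^{1/2}(P+r^{-2}).
$$
For small $\hbar$ we obtain $P\leq Cr^{-2}$.
\QED

\begin{lem}\label{removal}
A finite energy solution on $(D_1\setminus\{0\})\times\Si$ extends, up to gauge, smoothly over $\{0\}\times\Si$. If smooth solutions of bounded energy converge to it away from this slice, then the energy lost at the slice lies in $4\pi^2\Z$.
\end{lem}

\pf{}
Let $E(r)$ be the energy over $D_r$. In a gauge without angular component, the half circle of radius $r$ gives a path in $\cA(\Si)$ whose $L^2$-length satisfies $l(r)^2\leq CrE'(r)$. Join its ends to $\cL_{s=0}$ by keeping $x$ fixed and moving $s$. This adds length $O(r)$. Then close the path within $\cL_{s=0}$. We obtain a connection on $S^1\times\Si$. Its Chern-Simons invariant $\CS(r)\in\R/4\pi^2\Z$ does not depend on the closing path, because $N_0$ is simply connected \cite[Section~2]{SW}.

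By \cite[Section~1.4]{MW}, two $L^2$-close points of a gauge invariant Lagrangian with compact quotient are joined within it by a path of length at most a constant times their distance. The invariant of a loop is its symplectic action, which is bounded by the square of its length. So $|\CS(r)|\leq C(l(r)+r)^2$ when $l(r)+r$ is small, and trivially also otherwise.

Apply Stokes' theorem to a half annulus, completed by the families of flat connections just described. By (\ref{exact}) these families contribute $O(r)$. Let the inner radius tend to zero along a sequence with $l\to0$. We find
\begin{equation}\label{action}
E(r)\equiv\pm\CS(r)+O(r)\mod 4\pi^2 .
\end{equation}
For small $r$ this gives $E(r)\leq C(rE'(r)+r)$, hence $E(r)\leq Cr^\beta$ for some $\beta>0$. Interpolating with lemma~\ref{small} on dyadic half annuli gives $F\in L^p$ for some $p>2$.

Now apply Uhlenbeck's weak compactness theorem to the smooth translates $\A(s,t+\tau)$ as $\tau\to0$. The limit is a $W^{1,p}$-connection that is gauge equivalent to $\A$ away from the slice. Its slices are $L^p$-continuous, so it satisfies the boundary condition everywhere, and (a) applies. The last assertion follows by comparing (\ref{action}) for the sequence and for the limit, and then letting $r\to0$.
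\QED

The flat connections on $Y_e$ that satisfy the boundary condition correspond to flat connections on $V_e$, hence to points $\rho\in\rG^{k_e}$. This is a Morse-Bott situation in the sense of \cite{MMR}.

\begin{lem}\label{decay}
There are $\hbar,c>0$ with the following property. Let $E(s)$ be the energy of a solution on $[s,\infty)\times Y_e$, and suppose $E(0)\leq\hbar$. Then $E(s)\leq e^{-cs}E(0)$, and $|\nabla^kF|\leq C_kE(s-1)^{1/4}$ on $\{s\}\times Y_e$ for $s\geq1$. In temporal gauge the solution converges to a flat connection, with all derivatives, at the rate $e^{-\delta_1s}$, where $\delta_1=c/4$.
\end{lem}

\pf{}
Extend each slice $\{s\}\times Y_e$ by flat connections to a $W^{1,2}$-connection $A(s)$ on $\pd V_e$. Since $\pi_1(\pd V_e)$ is free, the flat connections in the Coulomb slice at a flat connection form a manifold tangent to the harmonic forms. If $\|F_A\|_{L^2}$ is small, then Uhlenbeck's theorem puts $A$ into such a slice, $L^4$-close to its center. Choose a flat $A'$ in the slice with $A-A'$ orthogonal to the harmonic forms. The elliptic estimate gives $\|A-A'\|_{W^{1,2}}\leq C\|F_A\|_{L^2}$. As $A'$ is a critical point of $\CS$ with value zero, we get $|\CS(A)|\leq C\|F_A\|^2_{L^2}$ in $\R/4\pi^2\Z$. This is trivially true for large curvature as well.

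The form $\la F\wedge F\ra$ vanishes on the bridges, so $E(s)\equiv\pm\CS(A(s))$. Hence $E\leq-CE'$. Lemma~\ref{small}, interior regularity and (b) bound all derivatives of $F$ uniformly, and interpolation gives the pointwise estimates. Integrating them in $s$ gives the convergence.
\QED

A connection with flat limits thus extends to $X$. One first scales $f$ to zero along the boundary, cuts off to the limits, and then extends by flat connections over the $V_e$ and over the slices of the bridges. Its {\bf charge} is $-\frac14p_1\in\Z-\frac14w^2$ of the resulting bundle. By Chern-Weil theory an instanton of charge $\kappa'$ has energy
\begin{equation}\label{energy}
E=4\pi^2\kappa'\pm\int_Ih_s(x(s))\,\rd s .
\end{equation}

\begin{prp}\label{compact}
Consider instantons of a fixed charge $\kappa'$ for convergent metrics and perturbations. A subsequence converges up to gauge, in $\cC^\infty_{\rm loc}$ away from $\ell'$ interior points and boundary slices, to an instanton of charge $\kappa'-\ell$ with an integer $\ell\geq\ell'$. If $\ell=0$, then the exponential decay on the ends is uniform along the subsequence.
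\end{prp}

\pf{}
The energy is bounded by (\ref{energy}). Lemma~\ref{small}, (b) and Uhlenbeck's theorems give convergence away from finitely many points and slices where energy concentrates. By lemma~\ref{removal} and its interior version the limit extends, and each singularity absorbs at least $4\pi^2$. The integral in (\ref{energy}) converges by bounded convergence. So the total loss, including the loss along the ends, is $4\pi^2\ell$. If it is zero, lemma~\ref{decay} applies uniformly.
\QED

We turn to the Fredholm theory. Fix $p=6$ and $0<\delta<\delta_1$, and let $W^{k,p}_\delta$ carry the weight $e^{\delta s}$ on the ends. Locally in $\rho\in\rG^{k_e}$ choose a smooth family of flat connections $a_e(\rho)$ with holonomy $\rho$. A {\bf configuration} is a connection that satisfies the boundary condition and differs on each end from some $a_e(\rho_e)$ by a form in $W^{1,p}_\delta$.

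A chart of the space of configurations at a smooth $\A$, with boundary slices $A(s)$, is
\begin{equation}\label{expmap}
a\longmapsto\A+a+\chi(t)\bigl(\Theta_s(\alpha)-A(s)-\alpha\bigr).
\end{equation}
Here $a$ satisfies the linearized boundary condition, $\alpha$ is its $\Si$-component in the collar, and $\Theta_s$ is centered at $A(s)$. In (\ref{chart}), the terms $\xi$, $\rd_A\xi$, $v$ are bounded in $W^{1,p}$ by $\alpha$, and $W^{1,p}$ is an algebra. So (\ref{expmap}) is smooth. It is local in $s$, so its derivatives are bounded uniformly for all weights $\geq1$ of bounded logarithmic derivative. Letting $\A$ vary in a smooth family accounts for the parameters $\rho_e$ and $f$.

Dividing by the gauge transformations in $1+W^{2,p}_\delta$ gives the configurations framed at each end. Dividing further by $\rG^n$ gives the space $\cB(W)$, with irreducible part $\cB^*(W)$. The linearized equation, with gauge fixing, is
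$$
\tilde D_\A(a,v)=\bigl(e^{-2\delta s}\rd_\A^*(e^{2\delta s}a),\ \rd_\A^+(a+\hat v)\bigr).
$$
Here $a\in W^{1,p}_\delta$ satisfies the boundary conditions in (c), $v\in\bigoplus\rT_{\rho_e}\rG^{k_e}$, and $\hat v$ is the corresponding variation of $\A$, which is supported on the ends.

\begin{lem}
There is $\delta_0>0$ such that $\tilde D_\A$ is Fredholm for all $\A$ and $0<\delta<\delta_0$.
\end{lem}

\pf{}
The Hessian on $Y_e$, acting on $\Omega^1\oplus\Omega^0$, is self-adjoint with compact resolvent \cite[Section~3]{SW}. Its kernel is $H^1\oplus H^0$ of $V_e$ with coefficients in $\ad\rho$, and $\dim H^1-\dim H^0=3k_e-3$. So when $\rho$ varies, all eigenvalues that leave zero belong to the summand ${\rm im}\,\rd\oplus\Omega^0$. The nonzero eigenvalues $\nu$ of $*\rd$ on coclosed forms therefore satisfy $|\nu|\geq\delta_0$ uniformly in $\rho$.

After conjugation by the weight, the limit operator of $\tilde D_\A$ has eigenvalues $\nu-\delta$ on coclosed forms. On the other summand they are of the form $\pm(\delta^2+\lambda)^{1/2}$, with $\lambda\geq0$ a Neumann eigenvalue of $\rd^*\rd$. So it is invertible. Together with (c) this gives the Fredholm property, by the parametrix construction in \cite[Section~6]{SW}.
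\QED

Near an irreducible instanton at which $\rd^+_\A$ is onto, the moduli space is thus a manifold of dimension $\ind\tilde D_\A-3n$. If all limits are irreducible and $\delta$ is small, we can use the unframed operator
$$
D_\A(a,v)=\bigl(\rd_\A^*a,\ \rd_\A^+(a+\hat v)\bigr),\qquad v\in\textstyle\bigoplus H^1(V_e;\ad\rho_e).
$$
It has index $\ind\tilde D_\A-3n$ and, after orienting $\cg$, the same determinant line.

\section{Gluing}\label{gluing}

The aim of this section is to prove theorem B. We show that the instanton count does not change under the following operation.

\begin{dfn}
A handle system is {\bf refined} by replacing each $V_e$ with a possibly empty collection of $1$-handlebodies $V_{e'}$ and bridges inside $V_e$, which prolong the bridges that ended on $V_e$. We require all maps $\pi_1V_{e'}\to\pi_1V_e$ to be onto.
\end{dfn}

The new exterior is obtained from $W$ by attaching a {\bf cap} $Z\subset V_e$ to each end. We give $Z$ an additional end $(-\infty,0]\times Y_e$, and write $W_T$ for the new exterior with necks $[0,T]\times Y_e$.

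\begin{ex}\label{chain}\rm
Take three short bridges $[0,1]\times H_i$ in the middle of the bridges of the trisection. Let them end on the six $1$-handlebodies $[-1,0]\times H_i^+$ and $[1,2]\times H_i^+$, where $H_i^+$ is $H_i$ with a thin collar added. Call the exterior $W'$. This system refines that of the trisection, since $\pi_1H_i$ maps onto the fundamental group of each adjacent sector.

Next, enclose each short bridge and its two $1$-handlebodies in a slightly larger thickening of $H_i$. These three $1$-handlebodies form a system without bridges, with exterior $W^\circ$. It is refined by the previous system, and also by the empty one. So we have a chain of refinements
$$
W_\Delta\longrightarrow W'\longleftarrow W^\circ\longrightarrow X .
$$
From now on $W$ is one of these four manifolds.
\end{ex}

On a cap we use the weight $e^{\delta s}$ on all ends, so that slow growth is allowed on the negative end. For an irreducible flat connection $\rho$ on $V_e$ let $D_Z$ be the unframed operator, with parameters $v$ for the positive ends. The limits on these ends are irreducible by the condition on $\pi_1$.

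\begin{lem}\label{cap}
For small $\delta$ the operator $D_Z$ is onto. Its kernel consists of closed forms and is isomorphic to $H^1(V_e;\ad\rho)$.
\end{lem}

\pf{}
The Neumann Laplacian $\rd^*\rd$ is invertible in the weighted spaces, since $\rho$ is irreducible on all ends. Thus it suffices to study $\rd^+$.

An element of the kernel gives a bounded form $a$ with $\rd^+a=0$ and exponentially decaying $\rd a$. Extend it over the bridges so that it is closed on each slice. There $\la\rd a\wedge\rd a\ra=0$, and Stokes' theorem gives $\|\rd a\|^2_{L^2(Z)}=-\int\la\rd a\wedge\rd a\ra=0$. The union of $Z$ and the bridges has the fundamental group of $V_e$. So $a$ defines a class in $H^1(V_e;\ad\rho)$, and each class has exactly one representative that satisfies the gauge condition.

Let $\beta$ be a self-dual form that annihilates the image of $\rd^+$. By (c) it is regular up to the boundary, and it is closed. The vanishing of the boundary term says that $\beta|_{\R\times\Si}=\rd s\wedge b(s)$ with $b(s)\in\rT\cL$. On the negative end $\beta$ decays by the choice of weight. On a positive end it has a harmonic limit, and this vanishes because $\beta$ annihilates the forms $\rd^+\hat v$.

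Extend $b(s)$ to closed forms on the handlebodies. This extends $\beta$ to a closed, exponentially decaying form on ${\rm int}\,V_e\setminus\bigcup V_{e'}$ whose square vanishes on the bridges. It is cohomologous, by a decaying primitive, to a closed form with compact support. That form is exact on $V_e$, since $V_e$ retracts to a graph. Hence $\|\beta\|^2_{L^2(Z)}=\int\la\beta\wedge\beta\ra=0$.
\QED

Choose a map $\Pi$ to $H^1(V_e;\ad\rho)$, given by integration over a compact part of $Z$, that sends closed forms satisfying the boundary condition to their classes. Then $(D_Z,\Pi)$ is bijective.

We now describe the linear gluing. Let $\A$ be a configuration on $W$ with irreducible limits. Cut it off to its limits, using the charts (\ref{expmap}), and extend it by flat connections to $\A_T$ on $W_T$. On $W_T$ use the weight $e^{\delta s}$ on the necks, and $e^{\delta T}$ times the weight of $Z$ on the caps. Define
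$$
D_T(a,v)=\bigl(\rd_{\A_T}^*a,\ \rd_{\A_T}^+(a+\hat v),\ \Pi a\bigr).
$$
Here $v$ has components for the ends of $W$ and for the positive ends of the caps. For an end of $W$, the form $\hat v$ is continued over the neck and the cap as a closed form. The other components of $v$, and the values of $\Pi$, carry the weight $e^{\delta T}$. The operator $D_T$ arises from $D_{\A_T}$ by adding the same finite dimensional space to domain and target. So the two have the same index and determinant line.

Suppose that $D_\A$ is made bijective by adding finitely many variables and equations supported in a compact set. Then the same additions make $D_T$ bijective for large $T$, and
\begin{equation}\label{inverse}
\text{the inverse is bounded independently of }T .
\end{equation}
Indeed, on the necks $D_T$ agrees with $D_Z$ and with $D_\A$, up to an error that is exponentially small in $s$, and the weights match. Patch the inverses on $W$ and on the caps with cutoff functions of slope $O(1/T)$ in the middle third of the necks. This gives left and right inverses up to an error $O(1/T)$. As in \cite{D3}, we obtain $\ind D_\A=\ind D_{\A_T}$ and an isomorphism $\det D_\A\cong\det D_{\A_T}$ that is continuous in compact families.

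\begin{prp}\label{index}
For each charge $\kappa'$ the corresponding part of $\cB^*(W)$ is connected, its determinant line bundle is trivial, and $\ind\tilde D_\A-3n=8\kappa'-3(1+b^+)$. The orientations can be chosen compatibly with linear gluing along the chain in example~\ref{chain}. The index formula also holds for reducible $\A$ and for $w=0$.
\end{prp}

\pf{}
Scaling $f$ reduces the claim to $f=0$. Fix the bundle over $X$. Let $\cC(W)$ be the space of connections on it that are flat near the $V_e$ and on all slices of the bridges. The flat connections on a handlebody form a contractible space: pull back along a retraction to a graph, and then scale. Applying this first on the $V_e$ and then on the bridges shows that $\cC(W)$ is weakly contractible.

By the extension procedure that defined the charge, every point of $\cB^*(W)$ can be deformed into the image of $\cC(W)$. Likewise every loop comes, up to homotopy, from a path in $\cC(W)$ with gauge equivalent ends. Reducible connections have infinite codimension. Reducible limits have codimension $2k_e-2\geq4$. So both can be avoided by paths and homotopies. This proves connectedness.

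For a refinement, gluing is the inclusion $\cC(W)\subset\cC(W_T)$ of two weakly contractible spaces, and it is equivariant for the gauge group of $X$. So it is onto on the fundamental groups of the configuration spaces. Hence one determinant line bundle is trivial if and only if the other is, and the indices agree. For $W=X$ all assertions are standard \cite{DK}. The index of $\tilde D_\A$ is locally constant at reducibles too, and the assumption on $w$ was not used.
\QED

\begin{rmk}\label{abelian}\rm
At the product connection $\tilde D$ is the sum of three copies of the operator on real valued forms, which therefore has index $n-1-b^+$. So moduli spaces of ${\rm U}(1)$-instantons have expected dimension $-b^+$. For $n>0$ the kernel consists of closed forms, as in lemma~\ref{cap}, and has dimension $n-1$ because $H^1(X)=0$. Thus the cokernel of $\rd^+$ on real valued forms has dimension $b^+$.
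\end{rmk}

We next define the counts. No instanton is flat, since it would extend to a flat connection on $X$ with $w_2\neq0$. An instanton that is reducible on an open set is reducible. Indeed, by \cite[Lemma~4.3.21]{DK} applied on the universal cover, it preserves a line in the adjoint bundle. The monodromy of this line is trivial on the meridians of the bridges, and these normally generate $\pi_1W$.

Call a metric and perturbation {\bf regular} if all instantons of charge at most $\kappa$ are irreducible and have $\rd^+$ onto. Then the moduli space $\cM_{\kappa-\ell}(W)$ is an oriented manifold of dimension $2m-8\ell$.

Regularity can be achieved by varying the metric in a fixed ball. The argument of Freed and Uhlenbeck \cite[Section~4.3]{DK} is local. It shows that a closed self-dual form which annihilates all these variations vanishes on an open set, and hence everywhere. This uses only compactly supported variations of the connection. So for generic metrics the limits are also transverse to the strata of reducible representations. The same argument applies to ${\rm U}(1)$-instantons. Their expected dimension is $-b^+\leq-2$, so they do not occur in generic paths of metrics either.

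The universal bundle over $\cB^*(W)\times W$ extends over $X$. So $S\in H_2(X)$ defines a line bundle over $\cB^*(W)$ with $c_1=-p_1/S$. This is pulled back from the space of irreducible restrictions to $K$ if the compact set $K$ is a neighbourhood of a surface representing $S$, or is the product of $\Si$ with a neighbourhood of a tripod. A {\bf constraint} with {\bf support} $K$ is a continuous section over that space. Constraints can be approximated by smooth ones, and these can be put in general position with respect to countably many smooth families of connections, as in \cite[Section~9.2]{DK}.

We use constraints for $S_1,\ldots,S_m$ such that
\begin{equation}\label{two}
\text{no interior point or boundary slice meets three of the supports.}
\end{equation}
They are {\bf admissible} if, for all $\ell\geq1$, no instanton of charge $\kappa-\ell$ satisfies all but $2\ell$ of them. Generic constraints are admissible, since
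\begin{equation}\label{count}
(2m-8\ell)-2(m-2\ell)=-4\ell .
\end{equation}
By proposition~\ref{compact} and (\ref{two}), the common zero set of admissible constraints in $\cM_\kappa(W)$ is compact. We define $\#(W)\in\Z$ as their relative Euler number. For transverse constraints this is the signed number of zeros. By definition $\#(X)=4^mD^w_X(S_1,\ldots,S_m)$.

\begin{lem}\label{invariance}
For fixed supports, $\#(W)$ does not depend on the regular metric and perturbation or on the admissible constraints. Two systems of supports $K_j$, $K_j'$ give the same number if every mixed system satisfies {\rm(\ref{two})}.
\end{lem}

\pf{}
By proposition~\ref{compact}, a small change of admissible constraints preserves admissibility and the count. So we may assume them to be generic. Join two choices by a generic path. By (\ref{count}) the lower strata have dimension $-4\ell+1<0$. The zeros therefore form a compact oriented cobordism.

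To change the supports, replace one constraint at a time by a linear homotopy over $\cM_\kappa(W)$. The zero set of the other $m-1$ constraints is already compact, because $-4\ell+2<0$. So the Euler number does not change.
\QED

\begin{prp}\label{glue}
For each refinement in example~\ref{chain}, with supports in a compact part of $W$, one has $\#(W_T)=\#(W)$.
\end{prp}

\pf{}
Take $f=0$ and a metric that is generic for $W$ and for all $W_T$ with $T\in\mathbb N$. For generic constraints there are finitely many zeros on $W$. They are transverse and have irreducible limits. Choose $\delta$ small for these limits.

The proof of proposition~\ref{compact} applies to instantons on $W_T$ with $T\to\infty$, and produces a limit on $W$. Admissibility on $W$ then has two consequences. The constraints are admissible on $W_T$ for large $T$. Moreover, every sequence of zeros on $W_T$ has a subsequence that converges to a zero on $W$ without loss of energy. It remains to show that each zero $\A$ on $W$ is approached by exactly one zero on $W_T$, with the same sign.

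{\it Existence.} Vary $\A_T$ by letting the flat connections on the necks and caps move in a slice for $H^1(V_e;\ad\rho_e)$, and similarly on the ends of the caps. Together with (\ref{expmap}) this assigns a connection to each small $(a,v)$ in the domain of $D_T$. Let $\Phi_T(a,v)$ consist of $\rd^*a$, the self-dual curvature, $\Pi a$, and the values of the constraints. Then $\|\Phi_T(0)\|\leq Ce^{(\delta-\delta_1)T}$. The derivative at zero is $D_T$ with the linearized constraints added, so it is uniformly invertible by (\ref{inverse}).

The second derivatives of $\Phi_T$ are bounded independently of $T$. For the terms containing $a$ this holds because the weight is at least $1$. For $a=0$, the curvature and its $v$-derivatives are $O(e^{-\delta_1s})$ on the necks. On the caps they vanish when the parameters of the ends of the caps do, and otherwise have compact support. So $\Phi_T$ has a unique zero in a ball of radius independent of $T$, and this zero tends to $0$. It is a transverse zero of the constraints. Its sign is that of $\A$, since the orientations were matched by the operators $D_T$.

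{\it Uniqueness.} Let zeros $\A'_T$ converge to $\A$ without loss of energy. The energy beyond a slice of a neck, including the cap, is congruent to the Chern-Simons invariant of that slice. So the proof of lemma~\ref{decay} applies. The curvature and its derivatives are $O(e^{-\delta_1s})$ on the neck, $O(e^{-\delta_1T})$ on the compact part of the cap, and $O(e^{-\delta_1(T+s)})$ on the ends of the cap.

Cover the compact part of the cap by finitely many radial gauges. The transition functions are constant up to $O(e^{-\delta_1T})$. Meridians have trivial holonomy, so these constants satisfy the relations of $\pi_1V_e$ to the same order. As this group is free, they are within $O(e^{-\delta_1T})$ of a flat cocycle. Thus in some gauge $\A'_T$ is within $O(e^{-\delta_1T})$ of a flat connection on $V_e$, with derivatives. Continue this gauge temporally along the neck and along the ends of the cap. On the neck the difference from the same flat connection is $O(e^{-\delta_1s})$. On compact parts of $W$ we have convergence to $\A$. The two gauges match up to an error that tends to zero and a sign, because the limit is irreducible. Since $\delta<\delta_1$, the connection $\A'_T$ is represented by some $(a,v)$ with norm tending to zero.

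It remains to achieve $\rd^*a=0$ and $\Pi a=0$. We apply a gauge transformation $\exp\xi$, and we change the parameter $v$ of the necks by $\dot v$ while keeping the connection fixed. Give $\dot v$ the weight $e^{\delta T}$. The linearized effect on $(\rd^*a,\Pi a)$ is a triangular operator with diagonal entries $\rd^*\rd$ and $-1$. The Neumann Laplacian is uniformly invertible, by patching as for (\ref{inverse}). So the implicit function theorem gives a small correction, and $\A'_T$ is the zero found above.
\QED

\pf{ of theorem B}
The count on $W_\Delta$ is well defined by lemma~\ref{invariance}. By proposition~\ref{glue} we have $\#(W_\Delta)=\#(W')$ for supports near tripods, and $\#(W')=\#(W^\circ)=\#(X)$ for supports near surfaces in $W^\circ$. It remains to compare the two kinds of supports in $W'$.

We may take the tripods in general position, with all crossings in a closed disc $\Delta_0\subset{\rm int}\,\Delta$ such that $\Delta_0\times\Si\subset W^\circ$. Since $\Si$ is null-homologous, each $S_j$ is represented by a surface disjoint from $\Delta_0\times\Si$. The complement of $W^\circ$ is a neighbourhood of a graph, so these surfaces can also be put in $W^\circ$. In general position, three surfaces have no common point, and the intersection points of two surfaces avoid all $\Gamma_j\times\Si$. Hence every mixed system of thin supports satisfies (\ref{two}), and lemma~\ref{invariance} applies.
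\QED

\section{Instantons and holomorphic triangles}\label{corr}

From now on $W=\Delta\times\Si$ carries the product metric. Anti-self-duality then means $F^{0,2}=0$ and $\Lambda F=0$. We write $A(z)$ for the slices of $\A$, and $\db_\A=\db_A+\db_\Delta$. A stable bundle has no nonzero traceless holomorphic endomorphism. So $\db_A$ is injective on $\Omega^0(\Si,\cg^{\mathbb C})$, and the stable connections form a principal bundle over $M^s$ for the complex gauge group modulo $\pm1$.\\

\pf{ of theorem C (i)}
Let $\A$ be a stable instanton. The equation $F^{0,2}=0$ says that $\pd_{\bar z}A^{0,1}$ is tangent to the complex gauge orbit. So $u_\A$ is holomorphic, and by lemma~\ref{decay} it is a triangle.

Conversely, let $u$ be a holomorphic triangle. Since $\Delta$ is contractible, $u$ lifts to a smooth family $A(z)$ of flat connections that converges exponentially on the ends. Choose the $\Delta$-components of a connection $\A_0$ such that the mixed components of its curvature are harmonic on each slice. They then represent $\rd u$, and so $F^{0,2}_{\A_0}=0$. Proposition~\ref{dirichlet} provides a complex gauge transformation $h^{1/2}$ that takes $\A_0$ to an anti-self-dual connection. It is the identity on the boundary and tends exponentially to the identity on the ends. So the result satisfies (\ref{bvp}) and is a stable instanton with triangle $u$.

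Finally let $\A,\A'$ be stable instantons with the same triangle. Their slices are related by complex gauge transformations $\gamma(z)$, which are unique up to sign and can thus be chosen smoothly. The $\db_\Delta$-components of $\gamma^*\A$ and $\A'$ differ by a holomorphic traceless endomorphism on each slice, so they agree. On the boundary and in the limits, $\gamma$ is an isomorphism between irreducible flat connections, hence unitary. By the uniqueness in proposition~\ref{dirichlet}, $\gamma$ is unitary everywhere.
\QED

\pf{ of theorem C (ii), (iii)}
The lift with flat slices is defined for every triangle and is a section of $\A\mapsto u_\A$. The fibre consists of a Hermitian metric that is standard on the boundary and at infinity, together with the $\Delta$-components of the connection. These choices are contractible, which gives the homotopy equivalence.

Let $\A$ be a smooth stable connection. The K\"ahler identities identify $\rd^*\oplus\rd^+$ with $\db^*\oplus\db$ acting on $(0,1)$-forms $\alpha+\varphi$, where $\alpha$ is the part along $\Si$ and $\varphi$ the part along $\Delta$. In place of the parameters $v$ we may use the spaces $W^{1,p}_{-\delta}$ with small $\delta$, and we do the same for $D_u$.

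Write $\alpha=\alpha_0+\db_A\zeta$ with $\alpha_0$ harmonic on each slice, so that $\alpha_0$ is a section of $u^*\rT M^s$. The boundary conditions say that $\alpha_0\in\rT L_{i,s}$, that $\zeta$ is skew-Hermitian, and that $\varphi$ evaluated on the normal vector is Hermitian. We have
$$
\db_\A(\alpha+\varphi)=\db_\Delta\alpha_0+\db_A(\varphi-\db_\Delta\zeta)+[F^{0,2},\zeta].
$$
The last term is a compact operator and vanishes for instantons, so we drop it. The operator then maps the subspace $\alpha_0=0$ to forms whose $(0,2)$-part lies in the image of $\db_A$. The operator induced on the quotients is a Cauchy-Riemann operator on $u^*\rT M^s$. It equals $D_u$ if $\A$ is an instanton, and in general differs from $D_u$ by a decaying term of order zero. So all assertions follow once we show that the Fredholm operator
$$
(\zeta,\varphi)\longmapsto\bigl(\db_A^*\db_A\zeta+\db_\Delta^*\varphi,\ \db_A(\varphi-\db_\Delta\zeta)\bigr)
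$$
between the subspaces is bijective. Its limit operators are invertible, so elements of its kernel and cokernel decay exponentially.

In the kernel we have $\varphi=\db_\Delta\zeta$, hence $\db_\A^*\db_\A\zeta=0$. We pair this with $\zeta$ and take the real part. The boundary term pairs a Hermitian with a skew-Hermitian matrix and vanishes. Thus $\db_\A\zeta=0$, and $\zeta=0$ by stability.

Let $(\psi,\gamma)$ annihilate the image, with $\gamma\in{\rm im}\,\db_A$. Its pairing with the full operator is of order zero, so it is of class $W^{1,p}$ by (c). Varying $\varphi$ shows that $\db_A^*\gamma=-\db_\Delta\psi$ and that $\psi$ is skew-Hermitian on the boundary. Varying $\zeta$ then gives ${\rm Re}\,\la\db_\A\psi,\db_\A\zeta\ra_{L^2}=0$. By density we may take $\zeta=\psi$. So $\psi=0$, and then $\gamma=0$.
\QED

\section{Transversality}\label{trans}

In this section we prove theorem A. The plan is to show first that every instanton meets the region where the boundary condition can be perturbed. We then exclude triangles in the singular set. After that the perturbations are effective enough to put all other degenerations in high codimension.

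\begin{lem}\label{map}
Every instanton, stable or not, defines a nonconstant continuous map $u:\bar\Delta\to M_\Si$ that is holomorphic in the interior. If $u$ takes a boundary arc into a closed subvariety, then it takes all of $\bar\Delta$ into it.
\end{lem}

\pf{}
Semistability is open, so the slices near the boundary and far out on the ends are semistable. The unstable slices lie over a compact analytic subset of ${\rm int}\,\Delta$, which is finite. Away from it $u$ is continuous, and holomorphic in the interior. The theta functions that embed $M_\Si$ in projective space are holomorphic on every holomorphic family of bundles \cite{BL}. So $u$ is meromorphic at the remaining points, and extends. It is nonconstant by (\ref{empty}). The last statement holds because a holomorphic function that vanishes continuously on a boundary arc is zero.
\QED

We claim that there is an invariant neighbourhood $U\subset N_0$ of the finite set of central representations with the following property. For all $\cC^\infty$-small $f$ and every instanton of charge at most $\kappa$,
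\begin{equation}\label{outside}
x(s)\notin\bar U\quad\text{for some }s\in{\rm int}\,I .
\end{equation}
Otherwise proposition~\ref{compact} would give an instanton for $f=0$ whose slices over $I$ are all central. Its map $u$ would be constant, contradicting lemma~\ref{map}.

We let $\cP$ be a small ball in a separable Banach space of smooth invariant functions supported in $I\times(N_0\setminus U)$. We use a norm $\sum\varepsilon_k\|f\|_{\cC^k}$ of Floer's type, chosen so that every invariant function supported in the interior of that set is a $\cC^\infty$-limit of elements of the space. Generic means belonging to a residual subset.

\begin{lem}\label{coker}
Let $\A$ be an instanton and let $z_1,\ldots,z_r\in\Delta$. Let $\beta$ be a self-dual form in the dual of $L^p_\delta$. Suppose that $\int\la\beta,\rd^+_\A a\ra$, for $a\in W^{1,p}_\delta$ with $a|_{\{s\}\times\Si}\in\rT\cL_s$, depends only on the Dolbeault classes of the forms $a^{0,1}|_{\{z_i\}\times\Si}$. Then, away from these slices, $\beta$ is the real part of a holomorphic $(2,0)$-form that is continuous up to the boundary. On the boundary it restricts to $\rd s\wedge b(s)$ with $b(s)\in\rT\cL_s$ harmonic. The same holds for real valued forms and the product connection.
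\end{lem}

\pf{}
Take $a^{0,1}=\db_\A(i\eta)$ with $\eta\in W^{2,p}_\delta(\Delta\times\Si,\cg)$ vanishing on the boundary. This $a$ vanishes on the boundary slices, and its Dolbeault classes are zero. Moreover $\rd^+_\A a$ is a constant multiple of $\rd_\A^*\rd_\A\eta$ times the K\"ahler form. The Dirichlet Laplacian is onto $L^p_\delta$ for small $\delta$. Hence the component of $\beta$ along the K\"ahler form vanishes. Away from the given slices, $\beta$ is closed and satisfies the boundary condition as in lemma~\ref{cap}. So its $(2,0)$-part is holomorphic. In particular $b(s)$ is the real part of a holomorphic $1$-form, and hence is harmonic.
\QED

The singular set $M_\Si\setminus M^s$ is the Kummer variety ${\rm Jac}(\Si)/\pm1$. The diagonal representations in $N_{i,s}$ form a Lagrangian torus ${\sf T}_{i,s}\subset{\rm Jac}(\Si)$ that is invariant under $-1$. The tori ${\sf T}_i$ for $f=0$ are affine, and ${\sf T}_{0,s}$ is the graph of $\rd(f_s|_{{\sf T}_0})$. It agrees with ${\sf T}_0$ near the fixed points of $-1$.

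\begin{prp}\label{kummer}
For generic $f\in\cP$, no instanton of charge at most $\kappa$ has $u(\bar\Delta)\subset M_\Si\setminus M^s$.
\end{prp}

\pf{}
Suppose that $u$ is such a map. It lifts to a two-valued holomorphic map $\pm v$ to the Jacobian. We first show that $v$ meets the fixed points of $-1$ only finitely often. Near a fixed point use unitary coordinates centered there, so that the squares $v_j^2$ of the components are single valued. They do not all vanish identically, so the common zeros are isolated in the interior. At a boundary point we may take the torus to be $\R^g$, and the $v_j^2$ extend by Schwarz reflection. At a corner we may take the two tori to be $\R^g$ and $\bigoplus e^{i\theta_j}\R$ with $\theta_j\geq0$. Then $e^{-2\theta_j(s+it)}v_j^2$ is bounded on the end and real on both sides. By reflection it is a holomorphic function of $e^{-\pi(s+it)}$ near zero. So the zeros do not accumulate anywhere in $\bar\Delta$.

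Therefore $v$ is an anti-invariant holomorphic map on a double cover of $\Delta$ with some number $q\geq0$ of interior branch points. It has boundary values in the ${\sf T}_{i,s}$ and converges exponentially on the ends.

Consider the universal space of such maps that satisfy (\ref{outside}), with the branch points and $f$ varying. Its linearization is onto. Indeed, an element of the cokernel is an anti-invariant holomorphic $1$-form with boundary values in the tangent spaces of the tori. Near a point as in (\ref{outside}), every even function on ${\sf T}_0$ is the restriction of an invariant function on $N_0$. The variations of $f$ depend freely on $s$, so they force the form to vanish on an arc, and hence identically. By the Sard-Smale theorem it now suffices to show that the index is negative.

Let $i_0$ be the index of $\db$ on maps $\Delta\to H^{0,1}(\Si)$ with boundary values in $H^1(H_i;\R)$ and free limits. An element of the kernel has zero area. So it is a constant in $\bigcap H^1(H_i;\R)=H^1(X;\R)=0$. By remark~\ref{abelian} the cokernel of $\rd^+$ on real valued forms has dimension $b^+$. By lemma~\ref{coker} its elements are real parts of holomorphic $2$-forms, and so they inject into the cokernel of this operator $\db$. Thus $i_0\leq-b^+$.

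Anti-invariant sections are sections of a twist by a line bundle with real boundary condition of Maslov index $-q$. This changes the index by $-qg$. The branch points contribute $2q$. The total is at most $-b^+-q(g-2)<0$.
\QED

\begin{prp}\label{generic}
For generic $f\in\cP$ the product metric is regular. Moreover, for $\ell,r\geq0$, the instantons of charge $\kappa-\ell$ with at least $r$ slices that are not stable are covered by countably many smooth families of dimension at most
$$
2m-8\ell-r(2g-4).
$$
For those that have in addition a reducible limit the bound is smaller by $4$.
\end{prp}

\pf{}
Take $f$ as in proposition~\ref{kummer}. By (\ref{outside}) and lemma~\ref{map}, each instanton of charge at most $\kappa$ has an interval $I'\subset I$ on which $x(s)$ is irreducible and outside $\bar U$. In particular the instanton is irreducible. We work in the open set of pairs $(\A,f)$ for which such an interval exists.

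Let $z_1,\ldots,z_r\in\Delta$ be distinct, and shrink $I'$ so that it avoids them. Let $C_i$ be the space of Dolbeault classes at $z_i$. This is $H^1(\Si,{\rm End}_0\,\mathcal E_{z_i})$ at an interior point, where $\mathcal E_z$ is the bundle defined by $A(z)$, and it is $\rT\cL_s/{\rm im}\,\rd_A$ at a boundary point. We claim that the linearized universal equation, together with evaluation in $\bigoplus C_i$, is onto $L^p_\delta\oplus\bigoplus C_i$, even if the limits are kept fixed.

The image is closed and has finite codimension. Suppose that it is annihilated by a form $\beta$ and by functionals on the $C_i$. Then lemma~\ref{coker} applies. A variation $\dot f$ supported over $I'$ is realized by a $1$-form supported near $I'\times\Si$, whose boundary slices are the Hamiltonian vector field of $\dot f_s$ modulo $\rT\cL_s$. Stokes' theorem gives
$$
\int_{I'}\rd\dot f_s\bigl([b(s)]\bigr)\,\rd s=0,\qquad [b(s)]\in\rT_{u(s)}L_{0,s}.
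$$
The differentials $\rd\dot f_s$ along the path can be prescribed freely in $s$. So $[b(s)]=0$ on $I'$, and $b(s)=0$ because it is harmonic. The holomorphic form $\beta^{2,0}$ thus vanishes on $I'\times\Si$, and hence everywhere. Then the functionals vanish too. This proves the claim.

So the universal moduli space is a Banach manifold, and on it the limits and the slices at the $z_i$ can be varied independently, in all directions transverse to the gauge orbits (the complex ones at interior points). There are three types of condition to impose.

At an interior point, a slice that is not stable has a line subbundle $\mathcal N$ of degree $d\geq0$. We add $\mathcal N$ and $z_i$ to the variables. The linearization in $\mathcal N$ of the condition that it is holomorphic is $\db$ on $\mathcal N^{-2}$. It has real index $2(1-g-2d)$, and $C_i$ maps onto its cokernel. So the condition is transverse and lowers the index by at least $2g-4$.

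At a boundary point, a slice that is not stable is reducible. The reducible strata of $\rG^g$ have codimension at least $2g-2$. With $z_i$ varying, the index drops by at least $2g-3$.

A reducible limit lowers the index by at least $2k_i-2\geq4$.

The Sard-Smale theorem, applied to these countably many universal spaces, proves the proposition.
\QED

\pf{ of theorem A}
By theorem C and proposition~\ref{index}, the triangles of index $2m$ correspond to the stable connections of charge $\kappa$. The codimensions found in the last proof show that a generic path of connections between two stable ones remains stable. So (i) follows from theorem C and propositions~\ref{index} and~\ref{generic}. We use the orientation that corresponds to the one of proposition~\ref{index}.

Let $K_j$ be the product of $\Si$ with a thin neighbourhood of $\Gamma_j$, so that (\ref{two}) holds. In the space of irreducible restrictions to $K_j$, let $O_j$ be the open set where all slices over $\Gamma_j$ are stable. It maps to $\cT_{\Gamma_j}$. Over $O_j$ the line bundle of section~\ref{gluing} is the pullback of the one over $\cT_{\Gamma_j}$. Indeed, the slices can be deformed within their complex gauge orbits to flat ones, keeping those at the feet fixed.

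Pull back $\sigma_j$ to $O_j$ and multiply it by a positive continuous function, chosen so that the product extends continuously by zero. We obtain a constraint $\sigma_j'$ with support $K_j$. An instanton satisfies $\sigma'_j$ if and only if either some slice over $\Gamma_j$ is not stable, or $\sigma_j(u|_{\Gamma_j})=0$.

Choose the $\sigma_j$ such that every subcollection is transverse, wherever it is defined, to the moduli spaces and to all the families in proposition~\ref{generic}. Suppose that an instanton of charge $\kappa-\ell$ satisfies all but $2\ell$ of the $\sigma_j'$. Choose $r$ points whose slices are not stable, including one on each tripod that has such a point, and with $r\geq1$ if there is any such point in $\Delta$. These lie on at most $2r$ tripods. So at least $m-2\ell-2r$ of the equations $\sigma_j(u|_{\Gamma_j})=0$ hold. The instanton therefore lies in a family of dimension at most
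$$
2m-8\ell-r(2g-4)-2(m-2\ell-2r)=-4\ell-r(2g-8).
$$
Since $g>4$, this forces $\ell=r=0$. A reducible limit is excluded in the same way.

Thus the constraints $\sigma_j'$ are admissible, and all their common zeros in $\cM_\kappa(W_\Delta)$ are stable instantons. By theorem C these are exactly the holomorphic triangles in (ii). They are transverse zeros of the $\sigma_j$ and form a compact set, so there are finitely many. Multiplying the sections by positive functions does not change the signs. Hence the signed count of the triangles is $\#(W_\Delta)$, and this equals $4^mD^w_X(S_1,\ldots,S_m)$ by theorem B.
\QED

\appendix
\section{The Dirichlet problem}

Donaldson proves the following in \cite[Theorem~1]{D2}. On a holomorphic bundle over a compact K\"ahler manifold with nonempty smooth boundary, every Hermitian metric over the boundary extends uniquely to a smooth metric with $\Lambda F=0$. We also use an inequality from \cite[Lemma~3.1]{Si}. For two metrics $h,h'$ of determinant one on a rank two bundle, the function $\sigma(h,h')=\log\frac12{\rm tr}(h^{-1}h')$ is nonnegative, vanishes only where $h=h'$, and satisfies
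\begin{equation}\label{sub}
\rd^*\rd\,\sigma(h,h')\leq C\bigl(|\Lambda F_h|_h+|\Lambda F_{h'}|_{h'}\bigr).
\end{equation}

\begin{prp}\label{dirichlet}
Let $\A_0$ be a smooth connection on $\Delta\times\Si$ with $F^{0,2}=0$ that converges exponentially, with all derivatives, to flat connections on the ends. Then $\db_{\A_0}$ admits a unique smooth Hermitian metric $h$ of determinant one with $\Lambda F_h=0$, with $h=1$ on the boundary, and with $h\to1$ on the ends. The convergence is exponential with all derivatives.
\end{prp}

\pf{}
Uniqueness follows from (\ref{sub}) and the maximum principle.

For existence, truncate the ends of $\Delta$ at $s=R$ and round the corners in a fixed way to obtain $\Delta_R$. Let $h_R$ be Donaldson's solution on $\Delta_R\times\Si$ with boundary value $1$, extended by $1$. It has determinant one because $\log\det h_R$ is harmonic. For small $\delta>0$ we can solve $\rd^*\rd b\geq C\sup_\Si|\Lambda F_{\A_0}|$ on $\Delta$ with $0\leq b\leq C'e^{-\delta s}$, since the Dirichlet Laplacian on a strip has a spectral gap. By (\ref{sub}) we get $\sigma(1,h_R)\leq b$.

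For $R'>R$ the function $\sigma(h_R,h_{R'})$ is subharmonic on $\Delta_R\times\Si$. On the boundary of this set and outside it, the function is $O(e^{-\delta R})$. So the $h_R$ converge uniformly, and the sequence with $R\in\mathbb N$ is equicontinuous.

The equation has the form $\rd^*\rd h=O(1+|\nabla h|^2)$. Suppose that the gradients were unbounded, and rescale at points where they are maximal. By the $W^{2,p}$-estimate for the Dirichlet problem, the rescaled metrics converge in $\cC^1_{\rm loc}$ to a limit with nonzero gradient. By equicontinuity the limit is constant, a contradiction. So the gradients are bounded, and elliptic estimates bound all higher derivatives uniformly. The limit $h$ is a smooth solution with $\sigma(1,h)\leq b$. Interpolation gives the decay of its derivatives.
\QED

\end{document}
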